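\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\col}[2]{\begin{bmatrix}#1\\ #2\end{bmatrix}}
\newcommand{\row}[2]{\begin{bmatrix}#1 & #2\end{bmatrix}}
\DeclareMathOperator{\ran}{ran}

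\title{Weyl functions and uniqueness for the cubic Schr\"odinger equation
without conditions at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cubic Schr\"odinger equation on the line, with a scalar or rectangular matrix unknown, is considered in the class of all distributional solutions whose nonlinear term is locally summable. In the defocusing case such a solution is determined by its initial value, whatever its growth at infinity. In the focusing case the same is true under a uniform integrability condition, which holds for all periodic and all bounded solutions. Some condition is necessary there, since the focusing equation has nonzero smooth solutions with compact support in time. The proofs use Weyl functions of Dirac systems and the corresponding inverse problem.
\end{abstract}

MSC(2020): 35Q55, 35A02, 34B20, 34L40, 37K15.

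Keywords: {\it nonlinear Schr\"odinger equation, unconditional uniqueness, Tychonoff solution, Dirac system, Weyl function, inverse problem.}

\section{Introduction}\label{intro}

The cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\I v_t+v_{xx}=2\sigma\, vv^*v, \qquad (x,t)\in\Omega:=\R\times[0,T),
\end{equation}
where $v$ is an $m_1\times m_2$ matrix function and $0<T\le\infty$, is called defocusing if $\sigma=1$ and focusing if $\sigma=-1$. It includes the scalar equation and its multicomponent versions. Its auxiliary linear system is the Dirac system
\begin{equation}\label{dirac}
\psi_x=(\I zj+Q)\psi,\qquad
j=\begin{bmatrix}I_{m_1}&0\\0&-I_{m_2}\end{bmatrix},\quad
Q=\begin{bmatrix}0&\I v\\-\I\sigma v^*&0\end{bmatrix},
\end{equation}
which is self-adjoint for $\sigma=1$ and skew-self-adjoint for $\sigma=-1$.

The right-hand side of \eqref{nls} is summable on compact subsets of $\Omega$ exactly when $v\in L^3_{\loc}(\Omega)$. By a {\it weak solution} we mean any $v\in L^3_{\loc}(\Omega)$ which satisfies \eqref{nls} in the sense of distributions for $0<t<T$. Then $v_t$ is locally summable in $t\in[0,T)$ with values in $H^{-2}_{\loc}(\R)$, so $t\mapsto v(\cdot,t)$ has a version which is continuous with values in that space. We always use this version, and call the distribution $v(\cdot,0)$ the initial value. The problem treated in this paper is whether a weak solution is determined by its initial value.

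There are two difficulties. The first is low regularity. It belongs to the question of unconditional uniqueness raised by Kato \cite{Ka}. For the scalar equation, uniqueness in $C([0,T);H^{1/6})$ was proved on the circle in \cite{GKO} and on the line in \cite{KOY}, and the Fourier--Lebesgue space $\mathcal{F}L^{3/2}$ on the circle is covered by \cite{OW}. These spaces are the largest in their scales which embed in $L^3$. Uniqueness fails for a generalized notion of solution in negative Sobolev spaces \cite{Chr}.

The second difficulty is the behaviour at infinity. Tychonoff's construction \cite{Ty} gives nonzero smooth solutions $\sum_n(-\I)^ng^{(n)}(t)x^{2n}/(2n)!$ of the linear equation $\I v_t+v_{xx}=0$ which vanish for $t\le0$. For elliptic and parabolic equations a superlinear absorption term removes such solutions \cite{Br}, but this rests on coercivity, which \eqref{nls} does not have. Non-decaying solutions of \eqref{nls} are being studied actively: see \cite{DSS} for bounded data, \cite{FLLZ} for almost periodic data, \cite{Kl} for global well-posedness in the modulation space $M^{\infty,1}$, and \cite{KWXZ} for global flows constructed with the help of Weyl functions. Uniqueness of bounded solutions of the Korteweg--de Vries equation was proved in \cite{CKV}.

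All uniqueness results for \eqref{nls} that we know of restrict in advance the behaviour of the solution at infinity. To our knowledge the problem was open even for smooth solutions with zero initial value, and also for periodic weak solutions. We obtain the following answers.
\begin{itemize}
\item For $\sigma=1$, every weak solution is determined by its initial value (Theorem \ref{TmU}).
\item For $\sigma=-1$, uniqueness holds among the weak solutions such that
\begin{equation}\label{U}
\lim_{\delta\to+0}\ \sup_{a\in\R,\ 0\le s\le T_1}\int_s^{s+\delta}\!\!\int_a^{a+1}\|v\|^3\,dx\,dt=0
\quad\text{for every } T_1<T
\end{equation}
(Theorem \ref{TmF}). This class contains all periodic weak solutions, and all weak solutions in $L^p(\Omega)$ with $3\le p\le\infty$.
\item For $\sigma=-1$, there is a nonzero solution in $C^\infty(\R^2)$ which vanishes outside the strip $0<t<1$ (Theorem \ref{TmN}).
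\end{itemize}

Our starting point is the paper \cite{FKRS} by Fritzsche, Kirstein, Roitberg and Sakhnovich. There the rectangular Weyl function of a self-adjoint Dirac system is non-expansive however fast the potential grows, and modulo $O(\E^{2\I lz})$ it depends only on the potential on $[0,l]$. Together with the Phragm\'en--Lindel\"of theorem, these facts lead to a local Borg--Marchenko theorem in the spirit of \cite{Si,GS}. We apply the same reasoning to the error in the evolution equation of the Weyl function. This yields the M\"obius law of evolution, known for classical solutions under boundedness assumptions (see \cite{Sa2,Sa3} and references therein), for every weak solution. The example in the focusing case comes from the recovery formula of \cite{FKRS}, with one sign changed as in \cite{Sa1}.

Section \ref{Fund} contains the construction of a continuous fundamental solution of the auxiliary systems. Weyl functions and their evolution are studied in Section \ref{Weyl}, and uniqueness for the defocusing equation is proved in Section \ref{Uniq}. Both results on the focusing equation are in Section \ref{Foc}.

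Throughout, $z=\xi+\I\eta$ with real $\xi,\eta$, and $\C_+$ is the half-plane $\eta>0$. A ray is a half-line issuing from $0$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\ran$ for the range and $[\,\cdot\,,\cdot\,]$ for the commutator. The indices $1,2$ refer to blocks of sizes $m_1,m_2$. We put $J=j$ if $\sigma=1$ and $J=I$ if $\sigma=-1$. A matrix $u$ is $J$-unitary if $u^*Ju=J$, and in that case $\|u^{-1}\|=\|u\|$. The letter $C$ denotes various constants.

\section{Construction of the fundamental solution}\label{Fund}

In this section $\sigma=\pm1$ and $v$ is a weak solution. Put
\begin{equation}\label{GF}
G=\I zj+Q,\qquad F=-2zG+F_0,\qquad F_0=\I j(Q_x-Q^2).
\end{equation}
Since $jQ=-Qj$, for smooth $Q$ we have $[j,F_0]=2\I Q_x$ and $[Q,F_0]=-\I j(Q^2)_x+2\I jQ^3$. Hence
\begin{equation}\label{zc}
G_t-F_x+[G,F]=H:=Q_t-\I j(Q_{xx}-2Q^3).
\end{equation}
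The diagonal blocks of $H$ vanish, $H_{12}=\I v_t+v_{xx}-2\sigma vv^*v$ and $H_{21}=\sigma H_{12}^*$. Note also that $\|Q\|=\|v\|$ and that $JQ$ and $JF_0$ are skew-Hermitian.

We want to solve $u_x=Qu$, $u_t=F_0u$. This is not immediate, because $v(\cdot,t)$ need not be a function for exceptional $t$, including $t=0$. The next lemma supplies the missing regularity. Its proof uses the smoothing estimate of Kenig, Ponce and Vega \cite[Section 2]{KPV}: if $\I U_t+U_{xx}=g$ on $\R^2$ and $U$ vanishes at some time, then
\begin{equation}\label{kpv}
\sup_x\|U_x(x,\cdot)\|_{L^2(\R)}\le C\int_\R\|g(x,\cdot)\|_{L^2(\R)}\,dx,
\end{equation}
where $U$ is understood as the Duhamel integral of $g$.

\begin{lemma}\label{LaK}
For $T_1<T$, $Y\subset\R$ and small $\delta>0$ put
\[
\kappa(\delta,Y)=\sup_{\substack{x_0\in Y\\ 0\le t_0\le T_1}}
\int_0^\delta\!\!\int_{|x-x_0|\le\sqrt\tau}
\Big(\frac{\|v(x,t_0+\tau)\|}{\tau}+\frac{\|v(x,t_0+\tau)\|^2}{\sqrt\tau}\Big)dx\,d\tau .
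\]
If $Y$ is bounded, then $\kappa(\delta,Y)\to0$ as $\delta\to0$. Under condition \eqref{U} this is true for $Y=\R$.
\end{lemma}

\begin{proof}
Fix $T_2\in(T_1,T)$ and let $\delta\le\min\{1,(T_2-T_1)/2\}$. In both cases the integral of $1+\|v\|^3$ over $[x_0-2,x_0+2]\times\Delta$, where $\Delta\subset[0,T_2]$ is an interval, is bounded and tends to zero with the length of $\Delta$, uniformly in $x_0\in Y$. Since $2\tau^{-1/2}\|v\|^2\le\tau^{-1}\|v\|+\|v\|^3$, it suffices to treat the term $\tau^{-1}\|v\|$.

Let $\chi(x,t)=\chi_1(x-x_0)\chi_2(t)$ be smooth, where $\chi_1=1$ on $[-1,1]$, $\chi_1$ is supported in $(-2,2)$, $\chi_2=1$ for $t\le(T_1+T_2)/2$, and $\chi_2=0$ for $t\ge T_2$. Then
\begin{gather*}
(\I\partial_t+\partial_x^2)(\chi v)=g_0+\partial_xg_1,\\
g_0=2\sigma\chi vv^*v+(\I\chi_t-\chi_{xx})v,\qquad g_1=2\chi_xv .
\end{gather*}
Duhamel's formula, which is valid in $H^{-2}(\R)$, gives
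\[
\chi v=\cD g_0+\partial_x\cD g_1,\qquad
(\cD g)(t)=\I\int_t^{T_2}\E^{\I(t-s)\partial_x^2}g(s)\,ds .
\]
Recall that the kernel of $\E^{\I t\partial_x^2}$ is $(4\pi\I t)^{-1/2}\E^{\I(x-y)^2/4t}$.

Put $\gamma(s)=\|g_0(\cdot,s)\|_{L^1}$. Then $\|(\cD g_0)(x,t)\|\le\int_t^{T_2}(s-t)^{-1/2}\gamma(s)\,ds$, and so the contribution of $\cD g_0$ is at most
\begin{align*}
2\int_{t_0}^{T_2}\gamma(s)&\int_0^{\min\{\delta,s-t_0\}}\frac{d\tau}{\sqrt{\tau(s-t_0-\tau)}}\,ds
\le2\pi\int_{t_0}^{T_2}\gamma(s)\min\Big\{1,\sqrt{\frac{\delta}{s-t_0}}\Big\}ds\\
&\le2\pi\int_{t_0}^{t_0+\sqrt\delta}\gamma(s)\,ds+2\pi\delta^{1/4}\int_0^{T_2}\gamma(s)\,ds .
\end{align*}
This tends to zero uniformly in $x_0$ and $t_0$.

To estimate $\partial_x\cD g_1$, let $0<r\le\delta$, $\lambda=r^{1/4}$, $|x-x_0|\le1$ and $t_0\le t\le t_0+r$. Only the values of $g_1$ at times $s\ge t_0$ matter. By \eqref{kpv} and H\"older's inequality, the part of $g_1$ with $t_0\le s\le t_0+2\lambda$ produces a function whose $L^2$ norm in $t$ is at most $C\lambda^{1/6}\|g_1\|_{L^3}$. For the remaining part we have $s-t\ge\lambda$ and $|x-y|\le3$, so the $x$-derivative of the kernel is at most $C\lambda^{-3/2}$. Thus
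\[
\|\partial_x\cD g_1(x,\cdot)\|_{L^2(t_0,t_0+r)}\le C\big(\lambda^{1/6}+r^{1/2}\lambda^{-3/2}\big)\le Cr^{1/24}.
\]
By the Cauchy--Schwarz inequality, the layer $r/2\le\tau\le r$ contributes at most $Cr^{1/24}$. Summation over $r=2^{-k}\delta$ gives $C\delta^{1/24}$.
\end{proof}

Let $\omega_\ve\ge0$ $(0<\ve\le1)$ be a standard mollifier supported in $[-\ve,\ve]$, and let $Q_\ve=\omega_\ve*Q$, with convolution in $x$ only. The map $t\mapsto Q_\ve(\cdot,t)$ is the integral of a locally summable function with values in $C^k[-L,L]$, for all $k$ and $L$. This justifies the differentiations below. Formulas \eqref{GF} and \eqref{zc} with $Q_\ve$ in place of $Q$ define $F_{0,\ve}$ and $H_\ve$, and \eqref{nls} gives
\begin{equation}\label{He}
H_\ve=2\I j\big(Q_\ve^3-\omega_\ve*Q^3\big)\to0\quad\text{in } L^1_{\loc}(\Omega).
\end{equation}
Define the $J$-unitary matrix function $u_\ve$ by
\[
u_\ve(0,0)=I,\qquad \partial_tu_\ve(0,t)=F_{0,\ve}(0,t)u_\ve(0,t),\qquad \partial_xu_\ve=Q_\ve u_\ve .
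\]
By \eqref{zc} at $z=0$, the difference $d=\partial_tu_\ve-F_{0,\ve}u_\ve$ satisfies $d_x=Q_\ve d+H_\ve u_\ve$. It vanishes at $x=0$, and therefore
\begin{equation}\label{ut}
\partial_tu_\ve=F_{0,\ve}u_\ve+u_\ve Z_\ve
=\I j\big((Q_\ve u_\ve)_x-2Q_\ve^2u_\ve\big)+u_\ve Z_\ve,
\end{equation}
where $Z_\ve(x,t)=\int_0^x(u_\ve^{-1}H_\ve u_\ve)(y,t)\,dy$.

\begin{proposition}\label{PnU}
Every sequence $\ve\to0$ has a subsequence along which $u_\ve$ converges uniformly on compact subsets of $\Omega$. The limit $u$ is continuous and $J$-unitary, and
\begin{equation}\label{ueq}
u_x=Qu,\qquad u_t=\I j\big((Qu)_x-2Q^2u\big).
\end{equation}
The first equation holds for each $t$ such that $v(\cdot,t)\in L^1_{\loc}(\R)$, and the second holds in distributions. If $\sigma=-1$ and \eqref{U} is satisfied, then $u$ is uniformly continuous on $\R\times[0,T_1]$ for every $T_1<T$.
\end{proposition}

\begin{proof}
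Step 1. Fix $L\ge2$ and $T_1<T$ with $v(\cdot,T_1)\in L^1_{\loc}(\R)$. Almost every $T_1$ has this property. Put $\kappa(\delta)=\kappa(\delta,[-L-1,L+1])$, and let $h_\ve$ be the $L^1$ norm of $H_\ve$ on $[-L,L]\times[0,T_1]$. Let $\wh u=u_\ve c$, where $c$ is a constant $J$-unitary matrix. Then \eqref{ut} holds for $\wh u$, with $\wh Z$ defined in the same way as $Z_\ve$. Denote by $M(t)$ the maximum of $\|\wh u\|$ on $[-L,L]\times[t,T_1]$.

Fix $\phi\in C_0^\infty(0,1)$ with $\phi\ge0$ and $\int\phi=1$. For $|x_0|\le L$ and $0\le t_0<t_0+\delta\le T_1$, with $\delta\le1$ small, put
\[
\phi_\tau(x)=\frac1{\sqrt\tau}\,\phi\Big(\pm\frac{x-x_0}{\sqrt\tau}\Big),\qquad
b(\tau)=\int\phi_\tau(x)\wh u(x,t_0+\tau)\,dx\quad(0<\tau\le\delta).
\]
The sign is chosen so that $\phi_\tau$ is supported in $[-L,L]$. We have $b(+0)=\wh u(x_0,t_0)$ and $\partial_\tau\phi_\tau=-\partial_x\big((x-x_0)\phi_\tau/(2\tau)\big)$. Integration by parts and \eqref{ut} give
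\[
b'(\tau)=\int\Big(\frac{x-x_0}{2\tau}\phi_\tau\,Q_\ve\wh u-\I j(\partial_x\phi_\tau)Q_\ve\wh u
-2\I j\phi_\tau Q_\ve^2\wh u+\phi_\tau\wh u\wh Z\Big)dx .
\]
The coefficients of $Q_\ve\wh u$ are $O(\tau^{-1})$, and $\phi_\tau=O(\tau^{-1/2})$. Moreover, $\|Q_\ve\|^k\le\omega_\ve*\|v\|^k$ for $k=1,2$ and almost all $t$. Consequently
\begin{equation}\label{main}
\|\wh u(x_0,t_0)-b(\delta)\|\le C_0\kappa(\delta)M(t_0)+h_\ve M(t_0)^3,
\end{equation}
where $C_0$ depends only on $\phi$.

Step 2. Take $c=u_\ve(0,T_1)^{-1}$. By the choice of $T_1$ and Gronwall's inequality, $M(T_1)\le M_0$ with $M_0$ independent of $\ve$. Using Lemma \ref{LaK}, fix $\delta$ such that $C_0\kappa(\delta)\le1/4$. Then \eqref{main} implies
\[
M(t)\le M(\min\{t+\delta,T_1\})+\tfrac14M(t)+h_\ve M(t)^3\qquad(0\le t\le T_1).
\]
Let $M_1=2^nM_0$, where $n\ge T_1/\delta$ is an integer. By \eqref{He}, $h_\ve(2M_1)^2\le1/4$ for small $\ve$. If $M(t)\le2M_1$, we get $M(s)\le2M(\min\{s+\delta,T_1\})$ for all $s\ge t$, and hence $M(t)\le M_1$. Since $M$ is continuous, it follows that $M(0)\le M_1$. As $u_\ve=\wh u\,\wh u(0,0)^{-1}$, we obtain $\|u_\ve\|\le M_1^2$ on $[-L,L]\times[0,T_1]$ for small $\ve$. In particular,
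\begin{equation}\label{Z}
\int_0^{T_1}\max_{|x|\le L}\|Z_\ve(x,t)\|\,dt\to0 .
\end{equation}

Step 3. Now take $c=I$, $|x_0|\le L-1$ and the plus sign. Let $(\Lambda_\delta u_\ve)(x_0,t_0)$ be the mean of $b(\tau)$ with respect to a smooth probability density supported in $(\delta/2,\delta)$. The operator $\Lambda_\delta$ is a convolution in $(x,t)$ with a smooth compactly supported kernel. By \eqref{main},
\begin{equation}\label{appr}
\|u_\ve-\Lambda_\delta u_\ve\|\le C_0\kappa(\delta)M(0)+h_\ve M(0)^3
\end{equation}
on $[-L+1,L-1]\times[0,T_1-\delta]$, where now $M(0)\le M_1^2$. For fixed $\delta$ the functions $\Lambda_\delta u_\ve$ are bounded and equicontinuous. Since $\kappa(\delta)\to0$ and $h_\ve\to0$, every sequence $u_{\ve_k}$ with $\ve_k\to0$ is totally bounded in the uniform norm on each compact subset of $\Omega$. A diagonal argument gives the subsequence. Equations \eqref{ueq} follow by passing to the limit, with the help of \eqref{ut} and \eqref{Z}.

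If $\sigma=-1$, then $M\equiv1$. In this case \eqref{appr} gives $\|u-\Lambda_\delta u\|\le C_0\kappa(\delta,\R)$ on $\R\times[0,T_1-\delta]$, and $\Lambda_\delta u$ is uniformly Lipschitz there. The last assertion follows from Lemma \ref{LaK}.
\end{proof}

\begin{remark}\label{RkI}
The function $u_\ve(\cdot,0)$ depends only on $v(\cdot,0)$. If two weak solutions $v$ and $\wt v$ have the same initial value, we pass to the limit along a common subsequence, so that $u(x,0)\equiv\wt u(x,0)$.
\end{remark}

Next we use $u$ to pass from \eqref{dirac} to a canonical system, as is done in \cite{FKRS} for fixed $t$. In the present context this is the gauge transformation of \cite{ZT}. Its advantage is that $Q_x$ disappears. Put
\begin{equation}\label{N}
\Sigma=u^{-1}ju,\qquad B=u^{-1}Qu,\qquad N(x,t,z)=-2\I z^2\Sigma-2zB .
\end{equation}
Since $\Sigma$ is continuous, the system
\begin{equation}\label{can}
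y_x=\I z\Sigma(x,t)y
\end{equation}
makes sense for every $t$. When $v(\cdot,t)\in L^1_{\loc}(\R)$, it is equivalent to \eqref{dirac} for $\psi=uy$. Let $w(x,a,t,z)$ be its fundamental solution with $w(a,a,t,z)=I$.

\begin{proposition}\label{PnC}
There is a set $X\subset\R$ of full measure with the following properties. If $a,x\in X$, then $v(a,\cdot)\in L^3_{\loc}[0,T)$, the function $w=w(x,a,t,z)$ is locally absolutely continuous in $t$, and
\begin{equation}\label{wt}
w_t=N(x,t,z)w-wN(a,t,z).
\end{equation}
\end{proposition}

\begin{proof}
Define $\Sigma_\ve,B_\ve,N_\ve,w_\ve$ from $u_\ve$ and $Q_\ve$ in the same way. The equations for $u_\ve$ give
\[
\partial_x\Sigma_\ve=[\Sigma_\ve,B_\ve],\qquad
\partial_t\Sigma_\ve=2\I\,\partial_xB_\ve+[\Sigma_\ve,Z_\ve].
\]
Hence $\I z\,\partial_t\Sigma_\ve-\partial_xN_\ve+[\I z\Sigma_\ve,N_\ve]=\I z[\Sigma_\ve,Z_\ve]$. As in the derivation of \eqref{ut}, we get
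\begin{equation}\label{wte}
\partial_tw_\ve=N_\ve(x,t,z)w_\ve-w_\ve N_\ve(a,t,z)
+\I z\,w_\ve\int_a^xw_\ve^{-1}[\Sigma_\ve,Z_\ve]w_\ve\,dy .
\end{equation}
Along a further subsequence, $Q_\ve(x,\cdot)\to Q(x,\cdot)$ in $L^3_{\loc}[0,T)$ for all $x$ in a set $X$ of full measure. Also, $w_\ve^{\pm1}\to w^{\pm1}$ locally uniformly. It remains to integrate \eqref{wte} in $t$ and to use \eqref{Z}.
\end{proof}

For $a\in X$ we define $R(a,t,z)$ by
\begin{equation}\label{R}
R_t=N(a,t,z)R,\qquad R(a,0,z)=I .
\end{equation}
The functions $R^{\pm1}$ are entire in $z$, of order at most $2$, and $R(a,t,0)=I$. Since $N(a,t,\ov z)^*J+JN(a,t,z)=0$, we also have
\begin{equation}\label{sym}
R(a,t,\ov z)^*JR(a,t,z)=J .
\end{equation}

\section{Weyl functions: estimates and evolution}\label{Weyl}

In this section $\sigma=1$ and $z\in\C_+$. We first give a quantitative form of the construction of the Weyl function used in \cite{FKRS}. It applies to \eqref{can} whenever $\Sigma=u^{-1}ju$ with a continuous $j$-unitary function $u(x)$. The variable $t$ is omitted for the moment.

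\begin{lemma}\label{LaW}
Let $a\in\R$, $l>0$ and $w=w(a+l,a,z)$. Then $w_{22}$ is invertible, the function $\vp_l=-w_{22}^{-1}w_{21}$ satisfies $\|\vp_l\|\le1$, and
\begin{equation}\label{dec}
\|w_{22}^{-1}\|\le\E^{-l\eta},\qquad\Big\|w\col{I}{\vp_l}\Big\|\le\E^{-l\eta}.
\end{equation}
The limit $\vp=\lim_{l\to\infty}\vp_l$ exists, is analytic in $\C_+$, and
\begin{equation}\label{disc}
\|\vp\|\le1,\qquad\|\vp-\vp_l\|\le4\E^{-2l\eta}.
\end{equation}
A solution $y$ of \eqref{can} satisfies $y^*jy\ge0$ on $\R$ if and only if $y_2(a)=\vp y_1(a)$.
\end{lemma}

\begin{proof}
We may take $a=0$. For a solution $y$ put $\rho=y^*jy=(uy)^*j(uy)$. Since $j\Sigma=u^*u$, we have
\begin{equation}\label{rho}
\rho'=-2\eta|uy|^2,\qquad|\rho|\le|uy|^2 .
\end{equation}
Thus $\rho$, $\E^{2\eta x}\rho$ and $\E^{-2\eta x}\rho$ are all non-increasing. If $y_1(0)=0$, then
\begin{equation}\label{grow}
-\rho(x)\ge\E^{2\eta x}|y_2(0)|^2\qquad(x\ge0),
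\end{equation}
which proves the assertions about $w_{22}$. If $y_2(0)=\vp_ly_1(0)$, then $y_2(l)=0$, and so $|y(l)|^2=\rho(l)\le\E^{-2\eta l}\rho(0)$. This gives $\|\vp_l\|\le1$ and the second inequality in \eqref{dec}.

Now let $y$ and $\wh y$ be two solutions for which $\rho\ge0$ on $[0,l]$ and $y_1(0)=\wh y_1(0)=c$. Put $d=y_2(0)-\wh y_2(0)$. By \eqref{rho},
\[
2\eta\int_x^l|uy|^2\,ds\le\rho(x)\le\E^{-2\eta x}|c|^2\qquad(0\le x\le l),
\]
and the same holds for $\wh y$. Applying \eqref{grow} to $y-\wh y$, we obtain
\[
(\E^{2\eta l}-\E^{2\eta x})|d|^2\le2\eta\int_x^l|u(y-\wh y)|^2\,ds\le4\E^{-2\eta x}|c|^2 .
\]
If $\E^{2\eta l}\ge2$, the choice $\E^{2\eta x}=\E^{2\eta l}/2$ gives $|d|\le4\E^{-2\eta l}|c|$. Otherwise this inequality follows from $|d|\le2|c|$.

In particular, $\|\vp_{l'}-\vp_l\|\le4\E^{-2\eta l}$ for $l'>l$, which proves the assertions about the limit. The same inequality shows that $\rho\ge0$ on $\R$ implies $y_2(0)=\vp y_1(0)$. Conversely, a solution with $y_2(0)=\vp y_1(0)$ is the limit, as $l\to\infty$, of solutions with $\rho\ge0$ on $(-\infty,l]$.
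\end{proof}

Replacing $x$ by $-x$ and $j$ by $-j$, we get the corresponding statement for the left half-line, with the two blocks interchanged.

\begin{definition}\label{DnW}
The subspaces $\cL_\pm(x,t,z)$ consist of the values at $x$ of those solutions of \eqref{can} for which $\pm y^*jy\ge0$ on $\R$. The Weyl functions $f_\pm(x,t,z)$ are given by
\begin{equation}\label{f}
u(x,t)\cL_+(x,t,z)=\ran\col{I}{f_+},\qquad
u(x,t)\cL_-(x,t,z)=\ran\col{f_-}{I}.
\end{equation}
\end{definition}

Since $u$ is $j$-unitary, the functions $f_\pm$ are well defined and $\|f_\pm\|\le1$. If $v(\cdot,t)$ is locally summable, then \eqref{rho} shows that $f_+(0,t,z)$ generates square summable solutions of \eqref{dirac} on $[0,\infty)$, so it is the Weyl function of \cite{FKRS}. Introduce the maximal function
\[
\cM(x,t)=\sup_{0<r\le1}\frac1r\int_{x-r}^{x+r}\|v(s,t)\|\,ds .
\]

\begin{proposition}\label{PnH}
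Let $a\in\R$ and $T_1<T$. Then $f_\pm(a,t,z)\to0$ uniformly in $t\in[0,T_1]$ as $z\to\infty$ along any ray in $\C_+$. Moreover, for almost all $t$,
\begin{equation}\label{max}
\eta\,\|f_\pm(a,t,z)\|\le1+\cM(a,t).
\end{equation}
\end{proposition}

\begin{proof}
By symmetry it suffices to consider $f_+$. Apply Lemma \ref{LaW} to $u(x,t)u(a,t)^{-1}$ in place of $u$. The corresponding $\vp$ is $f_+(a,t,z)$, and the corresponding $\Sigma$ tends to $j$ as $x\to a$, uniformly in $t\le T_1$. Take $l=\lambda/\eta$ with a fixed $\lambda>0$. Then $zl$ is constant on the ray and $w\to\E^{\I zlj}$, so that $\vp_l\to0$. By \eqref{disc}, the upper limit of $\sup_{t\le T_1}\|f_+\|$ is at most $4\E^{-2\lambda}$. Since $\lambda$ is arbitrary, the first assertion follows.

If $v(\cdot,t)$ is locally summable, then \eqref{dirac} gives $\partial_xf_+=-2\I zf_++Q_{21}-f_+Q_{12}f_+$. We multiply by $\E^{2\I z(x-a)}$, integrate over $[a,a+1]$ and use $\|f_+\|\le1$:
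\[
\|f_+(a,t,z)\|\le\E^{-2\eta}+2\int_0^1\E^{-2\eta s}\|v(a+s,t)\|\,ds
\le\frac{1+\cM(a,t)}{\eta}.\qedhere
\]
\end{proof}

The next theorem is the place where a condition at infinity would normally be required.

\begin{theorem}\label{TmE}
Let $v$ be any weak solution of \eqref{nls} with $\sigma=1$. Then
\begin{equation}\label{evol}
R(a,t,z)\cL_\pm(a,0,z)=\cL_\pm(a,t,z)
\end{equation}
for all $a\in X$, $0\le t<T$ and $z\in\C_+$.
\end{theorem}

\begin{proof}
We treat $\cL_+$; the reflection described above gives the proof for $\cL_-$. Let $\vp_l(t,z)$ and $\vp(t,z)$ be the functions of Lemma \ref{LaW} at the point $a$, where $a+l\in X$. By \eqref{disc}, $\vp$ is continuous in $t$. Differentiating the identity $w_{21}+w_{22}\vp_l=0$ and using \eqref{wt}, we get
\begin{equation}\label{ricl}
\partial_t\vp_l=\row{-\vp_l}{I}N(a,t,z)\col{I}{\vp_l}
-\row{0}{w_{22}^{-1}}N(a+l,t,z)\,w\col{I}{\vp_l}.
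\end{equation}
By \eqref{dec}, the norm of the last term is at most $\E^{-2l\eta}\|N(a+l,t,z)\|$.

Fix $t$ and consider the function
\[
\Theta(z)=\vp(t,z)-\vp(0,z)-\int_0^t\row{-\vp(s,z)}{I}N(a,s,z)\col{I}{\vp(s,z)}ds,
\]
which is analytic in $\C_+$. It satisfies two estimates:
\begin{equation}\label{two}
\|\Theta(z)\|\le C|z+\I|^2,\qquad\|\Theta(z)\|\le C_l|z+\I|^2\E^{-2l\eta}.
\end{equation}
The first follows from $\|\vp\|\le1$, and the second from \eqref{disc} and \eqref{ricl}. The constant $C$ does not depend on $l$. The constant $C_l$ involves the values of $v$ and $u$ on the line $x=a+l$, and we know only that it is finite.

By the second estimate, $h_l(z)=\E^{-2\I lz}(z+\I)^{-2}\Theta(z)$ is bounded in $\C_+$. By the first, $\|h_l\|\le C\E^{2l\eta_0}$ on the line $\eta=\eta_0>0$. The Phragm\'en--Lindel\"of theorem extends this bound to the half-plane $\eta\ge\eta_0$. Letting $\eta_0\to0$, we see that $C_l$ in \eqref{two} can be replaced by $C$. Now $l\to\infty$ gives $\Theta\equiv0$.

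Thus $\vp$ is absolutely continuous in $t$ and satisfies the Riccati equation $\vp_t=N_{21}+N_{22}\vp-\vp(N_{11}+N_{12}\vp)$. Let the invertible matrix function $c(t)$ solve $c_t=(N_{11}+N_{12}\vp)c$, $c(0)=I$. Then both sides of the equality
\[
R(a,t,z)\col{I}{\vp(0,z)}=\col{I}{\vp(t,z)}c(t)
\]
solve $Y_t=NY$ and agree at $t=0$. Hence the equality holds, and \eqref{evol} follows.
\end{proof}

\section{Cauchy problem and uniqueness theorem}\label{Uniq}

We can now prove the main result of the paper.

\begin{theorem}\label{TmU}
Let $v,\wt v\in L^3_{\loc}(\Omega)$ be weak solutions of \eqref{nls} with $\sigma=1$. If $v(\cdot,0)=\wt v(\cdot,0)$ as distributions, then $v=\wt v$ almost everywhere in $\Omega$.
\end{theorem}

The arguments of this section are written in terms of $J$, so that they can be used again for $\sigma=-1$. By the Hardy--Littlewood maximal theorem, $\cM\in L^2_{\loc}(\Omega)$. After removing a null set from $X$, we may assume that $\cM(a,\cdot)\in L^2_{\loc}[0,T)$ for all $a\in X$.

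\begin{lemma}\label{LaG}
Fix $a\in X$, $T_1<T$ and a ray $\Gamma$ in $\C_+$. Suppose that, for all large $z\in\Gamma$, relations \eqref{f}, \eqref{evol} and $\|f_\pm(a,t,z)\|\le1/2$ hold for all $t\le T_1$, and \eqref{max} holds for almost all $t\le T_1$. Then there is a constant $C$ such that
\begin{equation}\label{size}
C^{-1}|c|\le\E^{\mp4\xi\eta t}\,|R(a,t,z)c|\le C|c|
\end{equation}
for all large $z\in\Gamma$, all $t\le T_1$ and all $c\in\cL_\pm(a,0,z)$.
\end{lemma}

\begin{proof}
Let $c\ne0$. Put $y=R(a,t,z)c$, $\psi=u(a,t)y$ and $\rho(t)=y^*Jy=\psi^*J\psi$. By \eqref{N}, $JN=u^*(-2\I z^2Jj-2zJQ)u$. Since $JQ$ is skew-Hermitian,
\[
\rho'=8\xi\eta\,\psi^*Jj\psi-4\I\eta\,\psi^*JQ\psi .
\]
Here $\rho=|\psi_1|^2-\sigma|\psi_2|^2$ and $\psi^*Jj\psi=|\psi_1|^2+\sigma|\psi_2|^2$.

If $c\in\cL_+(a,0,z)$, then $\psi_2=f_+\psi_1$ by \eqref{evol}, and $|\psi_1|^2\le\frac43|\rho|$. If $c\in\cL_-(a,0,z)$, then $\psi_1=f_-\psi_2$ and $|\psi_2|^2\le\frac43|\rho|$. Therefore
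\[
\Big|\frac{\rho'}{\rho}\mp8\xi\eta\Big|
\le\frac43\Big(16|\xi|\eta\|f_\pm\|^2+8\eta\|v\|\,\|f_\pm\|\Big)
\le C\big((1+\cM)^2+\|v\|^2\big),
\]
where we used \eqref{max} and the fact that $|\xi|/\eta$ is constant on $\Gamma$. The right-hand side, taken at $(a,t)$, is summable over $[0,T_1]$ and does not depend on $z$. Finally, $|\rho|$ is comparable with $|\psi|^2$, and hence with $|y|^2$. Integration in $t$ gives \eqref{size}.
\end{proof}

In the proof below, two fundamental solutions are compared by means of Liouville's theorem. This is a familiar device of inverse spectral theory (see, e.g., \cite{Be}). Here it is applied in the time direction.

\begin{proof}[Proof of Theorem \ref{TmU}]
Objects associated with $\wt v$ are marked with a tilde. By Remark \ref{RkI}, $\Sigma(\cdot,0)=\wt\Sigma(\cdot,0)$, so the subspaces $\cL_\pm(a,0,z)$ are common to both solutions. By Proposition \ref{PnH} and Theorem \ref{TmE}, Lemma \ref{LaG} applies to both.

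Step 1. Fix $a\in X\cap\wt X$ and $t<T$, and put
\[
P(z)=\wt R(a,t,z)R(a,t,z)^{-1}.
\]
Let $z$ be a large point of a fixed ray in $\C_+$. A vector $y\in\cL_\pm(a,t,z)$ has the form $Rc$ with $c\in\cL_\pm(a,0,z)$. Hence \eqref{size}, applied to both solutions, gives $|Py|=|\wt Rc|\le C|y|$. Since $\|f_\pm\|\le1/2$, we have
\[
\Big\|\begin{bmatrix}I&f_-\\f_+&I\end{bmatrix}^{-1}\Big\|\le2 .
\]
In view of \eqref{f}, every vector $y$ is therefore a sum $y_++y_-$ with $y_\pm\in\cL_\pm(a,t,z)$ and $|y_\pm|\le C|y|$. Thus $P$ is bounded on every ray in $\C_+$. Interchanging the two solutions, we get the same for $P^{-1}$. By \eqref{sym}, $P(\ov z)=J(P(z)^{-1})^*J$, so $P$ is bounded on every non-real ray.

The six non-real rays $\arg z=\pi/6+k\pi/3$ divide the plane into angles of opening $\pi/3$, and $P$ is entire of order at most $2$. By the Phragm\'en--Lindel\"of and Liouville theorems, $P(z)\equiv P(0)=I$.

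So $\wt R(a,t,z)=R(a,t,z)$ for all $t$ and $z$. Differentiating in $t$ at $z=\pm1$ and using \eqref{N}, we get $\wt\Sigma(a,t)=\Sigma(a,t)$ for almost all $t$. This holds for almost all $a$, and hence $\wt\Sigma=\Sigma$ on $\Omega$ by continuity.

Step 2. The continuous function $D=\wt uu^{-1}$ now commutes with $j$, that is, it is block diagonal. For almost all $t$, formula \eqref{ueq} gives $D_x=\wt QD-DQ$. The right-hand side has zero diagonal blocks, so both sides vanish:
\begin{equation}\label{D}
D=D(t),\qquad\wt QD=DQ,\qquad D(0)=I .
\end{equation}
Given $T_1<T$, choose a mollifier $\omega$ so narrow that $b(t)=\int\omega(x)u(x,t)\,dx$ is invertible on $[0,T_1]$. By \eqref{ueq}, $b$ is absolutely continuous and
\[
b'=-\I j\int\big(\omega'Qu+2\omega Q^2u\big)dx .
\]
The same formulas hold for $\wt b$. From \eqref{D} we obtain both $\wt b=Db$ and $\wt b'=Db'$. Hence $D=\wt bb^{-1}$ is absolutely continuous and $D'=0$. Therefore $D\equiv I$ and $\wt Q=Q$.
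\end{proof}

Equation \eqref{nls} is invariant under translations and under $v(x,t)\mapsto\ov{v(x,t_*-t)}$, where the bar denotes entrywise conjugation. This gives the following corollary.

\begin{corollary}
Let $\sigma=1$. Two weak solutions which agree at one time $t_*\in[0,T)$ agree in $\Omega$. In particular, a weak solution which vanishes at one time is zero. A weak solution with a periodic initial value is periodic in $x$.
\end{corollary}

\section{Focusing equation: uniqueness and a counterexample}\label{Foc}

For $\sigma=-1$ we have no counterpart of the universal bound $\|\vp_l\|\le1$. Condition \eqref{U} provides a substitute for large $z$.

\begin{theorem}\label{TmF}
Let $v$ and $\wt v$ be weak solutions of \eqref{nls} with $\sigma=-1$ which satisfy \eqref{U}. If $v(\cdot,0)=\wt v(\cdot,0)$, then $v=\wt v$ almost everywhere in $\Omega$.
\end{theorem}

\begin{proof}
Let $\cL_\pm(x,t,z)$ now consist of the values at $x$ of the solutions of \eqref{can} which tend to zero at $\pm\infty$. These subspaces are determined by $\Sigma(\cdot,t)$. We shall verify the hypotheses of Lemma \ref{LaG}. The proof of Theorem \ref{TmU} then applies without change.

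Fix $T_1<T$ and a ray $\Gamma$ in $\C_+$, and put $l=1/\eta$. By Proposition \ref{PnU}, $u$ is unitary and uniformly continuous on $\R\times[0,T_1]$. Hence
\begin{equation}\label{T}
\cT:=u(x+l,t)\,w(x+l,x,t,z)\,u(x,t)^{-1}=\E^{\I zlj}+o(1)
\end{equation}
uniformly in this strip, as $z\to\infty$ along $\Gamma$. For large $z$ it follows that $\cT^*j\cT\le j-\frac12I$. Thus, for a solution $y$ of \eqref{can}, the functions $\psi=uy$ and $\rho=\psi^*j\psi$ satisfy
\begin{equation}\label{step}
\rho(x+l)\le\rho(x)-\tfrac12|\psi(x)|^2 .
\end{equation}
Note that $|y|=|\psi|$ changes by a bounded factor on any interval of length $l$.

If $\rho(x)<0$ at some point, then $\rho(x+nl)\le(3/2)^n\rho(x)$, and $|y|\to\infty$ at $+\infty$. If $\rho(x+nl)\ge0$ for some $x$ and all $n\ge0$, then $\sum_n|\psi(x+nl)|^2<\infty$, and $y\to0$ at $+\infty$. So every solution tends either to zero or to infinity, and the subspace $u\cL_+$ is $j$-nonnegative.

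The solutions with $\psi_2(x+nl)=0$ form an $m_1$-dimensional space, and they satisfy $\rho(x+kl)\ge0$ for $0\le k\le n$. Taking a limit point of these spaces as $n\to\infty$, we get $\dim\cL_+=m_1$. Hence $f_+$ is defined by \eqref{f} for all $x$, and $\|f_+\|\le1$. The proof of \eqref{max} is the same as before. For $\psi(x)\in u\cL_+$, formula \eqref{T} also gives
\[
0\le\rho(x+l)=\E^{-2}|\psi_1(x)|^2-\E^2|\psi_2(x)|^2+o(1)|\psi(x)|^2,
\]
so that $\|f_+\|\le1/2$ for large $z$. The corresponding facts about $\cL_-$ follow by reflection.

It remains to prove \eqref{evol}. By \eqref{wt}, for $a,x\in X$ we have
\[
w(x,a,t,z)R(a,t,z)=R(x,t,z)\,w(x,a,0,z).
\]
By \eqref{U}, there are points $x_n\in X$ with $x_n\to\pm\infty$ for which the integrals $\int_0^{T_1}\|v(x_n,t)\|\,dt$ are bounded. Then $R(x_n,t,z)$ is bounded in $n$. If $c\in\cL_\pm(a,0,z)$, the solution $w(x,a,t,z)R(a,t,z)c$ tends to zero along $x_n$. By the alternative above, it tends to zero at $\pm\infty$. This gives one inclusion in \eqref{evol}, and the dimensions of the two sides are equal.
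\end{proof}

For the scalar equation of either sign, every initial value in $L^2$ on the line \cite{Ts} or on the circle \cite{Bo} generates a global solution which is continuous in $L^2$, conserves the $L^2$ norm, and belongs to $L^4$ in $(x,t)$ on bounded time intervals. These solutions satisfy \eqref{U} by H\"older's inequality. Theorems \ref{TmU} and \ref{TmF} therefore give a regularity statement.

\begin{corollary}
Let $v$ be a scalar weak solution whose initial value lies in $L^2(\R)$, or is periodic and locally square summable. If $\sigma=-1$, assume \eqref{U}, which is automatic if $v$ is periodic. Then $v$ is the solution constructed in \cite{Ts} or \cite{Bo}, respectively. In particular, it conserves the $L^2$ norm.
\end{corollary}

Now we show that \eqref{U} cannot simply be omitted. It is enough to consider $m_1=m_2=1$, since a scalar solution can be placed in one entry of a zero matrix. The closest earlier example known to us is that of Cohen and Kappeler \cite{CK} for the Korteweg--de Vries equation, where the existence time of the solution depends on $x$.

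\begin{theorem}\label{TmN}
The equation $\I v_t+v_{xx}+2|v|^2v=0$ has a solution $v\in C^\infty(\R^2)$ such that $v(\cdot,t)\equiv0$ for $t\notin(0,1)$ and $v(\cdot,t)\not\equiv0$ for $t\in(0,1)$.
\end{theorem}

In \cite{FKRS} the potential on $[0,x]$ is recovered by inverting the operator $I-\cA\cA^*$, where $\cA$ is a triangular convolution whose kernel is the Fourier transform of the Weyl function. In the skew-self-adjoint case the operator is $I+\cA\cA^*$ (compare \cite{Sa1}). It is invertible however fast the kernel grows, even if the Weyl function exists only as a formal series. The next lemma is the version of this procedure that we need. Equations \eqref{krein} in its proof go back to Krein.

\begin{lemma}\label{LaI}
Let $A(s,t)$ be infinitely differentiable on $\C\times\R$ and entire in $s$. For $x>0$ define operators in $L^2(0,x)$ by
\[
(\cA h)(s)=\int_0^sA(s-r,t)h(r)\,dr,\qquad S=I+\cA\cA^*,
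\]
and put $p(x,t)=-\big(S^{-1}A(\cdot,t)\big)(x)$. Then $p$ extends to a function in $C^\infty(\R^2)$ such that $p$ and $p_t$ are real analytic in $x\in\R$. Furthermore, there is a formal series $f=\sum_{n\ge1}f_n(x,t)\mu^n$ with smooth coefficients such that
\begin{equation}\label{fx}
f_x=\mu^{-1}f+p+\ov pf^2\quad(x\ge0),\qquad
f\big|_{x=0}=\sum_{n\ge0}\partial_s^nA(0,t)\mu^{n+1}.
\end{equation}
\end{lemma}

\begin{proof}
The substitution $s=x\theta$ turns $\cA$ into the operator
\[
h\mapsto x\int_0^\theta A\big(x(\theta-\theta'),t\big)h(\theta')\,d\theta'
\]
on $[0,1]$, which is defined for all real $x$. This operator and its $L^2$ adjoint are compact in each space $C^n[0,1]$. Both extend to families which are entire in $x$ and smooth in $(x,t)$. For real $x$ we have $S\ge I$ in $L^2$, so $S$ is invertible in $C^n[0,1]$ by the Fredholm alternative. This proves the assertions about $p$. It also shows that the functions $\beta=-S^{-1}A$ and $\alpha=\cA^*\beta$ are smooth in $(x,t,\theta)$.

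We return to the variable $s$, omit $t$, and write $\alpha(x,s)$ and $\beta(x,s)$. Then
\begin{equation}\label{ab}
\beta+\cA\alpha=-A,\qquad\alpha-\cA^*\beta=0,\qquad\beta(x,x)=p,\qquad\alpha(x,x)=0,
\end{equation}
where $(\cA^*h)(s)=\int_s^x\ov{A(r-s)}h(r)\,dr$. Put $h^\#(s)=\ov{h(x-s)}$, so that $(\cA h)^\#=\cA^*h^\#$. Differentiation of \eqref{ab} in $x$ gives
\[
\beta_x+\cA\alpha_x=0,\qquad\alpha_x-\cA^*\beta_x=pA^\#.
\]
Applying $\#$ to \eqref{ab}, we see that the pair $-p\beta^\#$, $p\alpha^\#$ satisfies the same system as the pair $\alpha_x$, $\beta_x$. Since $S$ is invertible, this system has only one solution. Hence
\begin{equation}\label{krein}
\alpha_x=-p\beta^\#,\qquad\beta_x=p\alpha^\#.
\end{equation}

Introduce the functions
\begin{align*}
k_1(x,s)&=-\int_0^x\ov{\beta(x,r)}A(s+r)\,dr,\\
k_2(x,s)&=A(x+s)+\int_0^x\alpha(x,r)A(x+s-r)\,dr .
\end{align*}
They are smooth up to $x=0$, as the substitution $r=x\theta$ shows. From \eqref{ab} and \eqref{krein} we get
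\[
\partial_xk_1=-\ov pk_2,\qquad(\partial_x-\partial_s)k_2=pk_1,\qquad k_2(x,0)=-p .
\]
Therefore the formal series
\[
\psi_1=1+\sum_{n\ge0}\partial_s^nk_1(x,0)\mu^{n+1},\qquad
\psi_2=\sum_{n\ge0}\partial_s^nk_2(x,0)\mu^{n+1}
\]
satisfy $\partial_x\psi_1=-\ov p\psi_2$ and $\partial_x\psi_2=\mu^{-1}\psi_2+p\psi_1$. Since $k_1(0,s)=0$ and $k_2(0,s)=A(s)$, the quotient $f=\psi_2/\psi_1$ satisfies \eqref{fx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TmN}]
Step 1. Let $g(t)=\exp(-t^{-2}-(1-t)^{-2})$ on $(0,1)$ and $g=0$ elsewhere. This is a standard Gevrey function: $|g^{(k)}|\le K^{k+1}(k!)^{3/2}$ for some $K$ and all $k\ge0$. Define
\begin{equation}\label{cn}
c_1=g,\qquad c_{n+1}=\I c_n'-\ov g\sum_{k=1}^{n-1}c_kc_{n-k}\quad(n\ge1).
\end{equation}
We claim that
\begin{equation}\label{gev}
|c_n^{(k)}|\le K^{n+k}\big((n+k)!\big)^{3/2}.
\end{equation}
Put $\wh g(t)=K/(1-Kt)$, so that $\wh g^{(k)}(0)=K^{k+1}k!$ and $\wh g'=\wh g^2$. Define $\wh c_1=\wh g$ and $\wh c_{n+1}=\wh c_n'+\wh g\sum_{k=1}^{n-1}\wh c_k\wh c_{n-k}$. The function $c_n^{(k)}$ is a polynomial in $g$, $\ov g$ and their derivatives, with at most $n+k$ differentiations in each monomial. Since $\prod k_i!\le(\sum k_i)!$, a term by term comparison gives
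\[
|c_n^{(k)}|\le\big((n+k)!\big)^{1/2}\,\wh c_n^{(k)}(0).
\]
Now $\wh c_n=a_n\wh g^n$, where $a_1=1$ and $a_{n+1}=na_n+\sum_{k=1}^{n-1}a_ka_{n-k}$. Induction gives $a_n\le n!$, because $k!(n-k)!\le(n-1)!$ for $0<k<n$. Hence $\wh c_n^{(k)}(0)\le K^{n+k}(n+k)!$, and \eqref{gev} follows.

By \eqref{gev}, the function
\[
A(s,t)=\sum_{n\ge1}c_n(t)\frac{s^{2n-1}}{(2n-1)!}
\]
satisfies the conditions of Lemma \ref{LaI}. Let $p$ and $f$ be given by that lemma, and put $v=\I\ov p$. Then $Q_{21}=p$ and $Q_{12}=-\ov p$. For $t\notin(0,1)$ we have $A(\cdot,t)\equiv0$, and so $v(\cdot,t)\equiv0$. Formula \eqref{fx} gives $f_1=-p$, $f_2=-p_x$ and $f|_{x=0}=\sum_{n\ge1}c_n\mu^{2n}$. Thus
\begin{equation}\label{bc}
p(0,t)=0,\qquad p_x(0,t)=-g(t).
\end{equation}
In particular, $v(\cdot,t)\not\equiv0$ for $0<t<1$.

Step 2. It remains to show that the matrix $H$ in \eqref{zc} vanishes. Put $\mu^{-1}=-2\I z$. For a $2\times2$ matrix $Y$ write $r_Y(f)=Y_{21}+(Y_{22}-Y_{11})f-Y_{12}f^2$. Then \eqref{fx} reads $f_x=r_G(f)$. Consider the formal Laurent series
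\[
E=f_t-r_F(f)=\sum_nE_n(x,t)\mu^n .
\]
The identity $r_G'r_F-r_F'r_G=r_{[G,F]}$, in which the prime denotes $d/df$, together with \eqref{zc} gives
\begin{equation}\label{Ex}
E_x=(\mu^{-1}+2\ov pf)E+H_{21}-H_{12}f^2\qquad(x\ge0).
\end{equation}
Comparing coefficients, starting from the lowest power of $\mu$, we find that $E_n=0$ for $n\le0$ and $E_1=-H_{21}$. Recall also that $H_{12}=-\ov{H_{21}}$. At $x=0$, formulas \eqref{GF} and \eqref{bc} give
\[
E=f_t-\I g+\I\mu^{-2}f+\I\ov gf^2,
\]
and this series vanishes by \eqref{cn}.

Fix $t$. Suppose that all coefficients of $E$ are $O(x^k)$ as $x\to+0$, which we have just proved for $k=1$. Then $H=O(x^k)$, and \eqref{Ex} shows that all coefficients of $E$ are $O(x^{k+1})$. By induction, $H(\cdot,t)$ vanishes to infinite order at $x=0$. Since it is real analytic on $\R$, it vanishes identically.
\end{proof}

\begin{remark}
We do not determine the exact rate of growth at which uniqueness is lost in the focusing case. Note also that Theorems \ref{TmU} and \ref{TmF} make no assertion about the existence of a weak solution with a given initial value.
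\end{remark}

\end{document}
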